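\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{hyp}{Assumption}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\N}{\mathbb N}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}\newcommand{\Eb}{\mathbb E}
\newcommand{\one}{\mathbf 1}\newcommand{\bn}{\mathbf n}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\def\aaa{{\mathcal A}}\def\bbb{{\mathcal B}}\def\ddd{{\mathcal D}}
\def\eee{{\mathcal E}}\def\hhh{{\mathcal H}}\def\jjj{{\mathcal J}}
\def\kkk{{\mathcal K}}\def\LL{{\mathcal L}}\def\vvv{{\mathcal V}}

\title[Cutoff for the Metropolis algorithm of hard spheres]
{Spectral asymptotics and cutoff for the Metropolis algorithm of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

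\begin{document}
\begin{abstract}
We consider $N$ hard spheres of diameter one on a torus of side $L$ and
dimension $d\ge2$, and the Metropolis algorithm which displaces one sphere at a
time by at most $h$. The step $h>2$ is fixed and the density tends to a small
positive limit. We find the asymptotics of all low eigenvalues, with their
multiplicities. We then prove that the worst case total variation distance to
equilibrium has a cutoff after $NL^2\log N/(8\pi^2D)$ steps, where $D$ is the
bulk diffusion coefficient.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$ and $\Pi_L=(\R/L\Z)^d$. A \emph{configuration} is a subset of
$\Pi_L$ or $\R^d$ whose points are at mutual distances at least $1$. Let
$\Omega$ be the set of configurations of $N$ points in $\Pi_L$ and $\mu$ the
normalized Lebesgue measure on $\Omega$. We write $\xi\pm x$ for the
configuration $\xi$ with the point $x$ added or removed, and
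$\vvv(\xi)=\{y,\ d(y,\xi)\ge1\}$ for its vacant set. Let $k_h$ be the uniform
probability density on $B(0,h)$. The Metropolis algorithm picks a sphere at
random, proposes a displacement of law $k_h$, and accepts it if no overlap is
created. Its kernel $t(\eta,d\eta')$ defines the operator $T=1+N^{-1}\LL$, where
\begin{equation}
\LL F(\eta)=\sum_{x\in\eta}\int_{\vvv(\eta-x)}k_h(y-x)
\big(F(\eta-x+y)-F(\eta)\big)dy .
\end{equation}
This operator is self-adjoint on $L^2(\mu)$.

Up to the shape of the proposal and the order in which the spheres are visited,
this is the chain for which the method was invented \cite{MRRTT}. Its rate of
convergence is a central example in the survey \cite{Di09}. Diaconis, Lebeau and
Michel \cite{DLM} proved that the space of hard discs is connected and Lipschitz
when $N/L$ is small, and analysed the algorithm when $h\to0$ with $N$ and $L$
fixed. Michel \cite{Mi} extended their spectral and total variation estimates to
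domains with cusps. Simulations take place in another regime: the step and the
density are fixed and $N\to\infty$. There, rapid mixing is known at low density
for chains which can send a sphere anywhere \cite{KMM,HM} or which create and
destroy spheres \cite{KVZ,GJ}. For local moves the case $d=1$ is treated in
\cite{KMM}. When $d\ge2$ we know of no published polynomial bound; the
obstacles are discussed in \cite{HN}. We determine the sharp behavior of the
algorithm in this regime, under two assumptions.

\begin{hyp}\label{hyp1}
The step $h$ is fixed and $h>2$.
\end{hyp}
\begin{hyp}\label{hyp2}
One has $L\to\infty$ and $N/L^d\to\rho\in]0,\rho_0[$, where $\rho_0>0$ is a
small constant depending only on $d$.
\end{hyp}

The results involve the infinite volume equilibrium states, for which we use the
following classical facts (see \cite[Ch.~4]{Ru}, and \cite{GJ} for a larger
range of activities). For $\lambda$ small and any Borel set $S\subset\R^d$,
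there is a unique law $\pi$ on configurations in $S$ such that
\begin{equation}\label{GNZ}
\pi\Big(\sum_{x\in\eta}\Phi(x,\eta-x)\Big)
=\lambda\,\pi\Big(\int_{S\cap\vvv(\eta)}\Phi(x,\eta)dx\Big)
\quad\text{for all }\Phi\ge0 .
\end{equation}
Covariances of bounded functions depending on two balls of given radius decay
exponentially with the distance, uniformly in $S$. For $S=\R^d$ this law is
invariant under isometries, its density $\rho\in[\lambda/2,\lambda]$ is a
continuous increasing function of $\lambda$, and we denote it by $\pi_\rho$. The
variance of the number of points per unit volume has a limit
$\chi(\rho)\ge\rho/2$.

Let $\tau_z$ be the translation of configurations by $-z$. A function is
\emph{local} if it depends only on the points of a fixed bounded set. If $u$ is
bounded and local, the formal sum $\Sigma u=\int u\circ\tau_z\,dz$ has well
defined increments. We set $D(\rho)=\sigma(\rho)/\chi(\rho)$, with
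\begin{multline}\label{sigma}
\sigma(\rho)=\inf_u\frac12\,\pi_\rho\Big(\sum_{x\in\eta\cap[0,1]^d}
\int_{\vvv(\eta-x)}k_h(y-x)\\
\times\big(y_1-x_1+\Sigma u(\eta-x+y)-\Sigma u(\eta)\big)^2dy\Big).
\end{multline}

\begin{prop}\label{prop:D}
Under Assumption \ref{hyp1} there is $c>0$ such that
$c\rho\le D(\rho)\le h^2/(d+2)$ for all $\rho\in]0,4\rho_0]$.
\end{prop}

Put $\gamma=4\pi^2D(\rho)$ and define integers $p_j$ by
$$
\sum_{j\ge0}p_jx^j=\prod_{k\in\Z^d\setminus\{0\}}(1-x^{|k|^2})^{-1},
$$
so that $p_0=1$ and $p_1=2d$. Our first theorem describes the spectrum near $1$.

\begin{thm}\label{th:spec}
Suppose that Assumptions \ref{hyp1} and \ref{hyp2} hold. Let $J\in\N$ and
$0<\epsilon<\gamma/2$. For $L$ large, the spectrum of $NL^2(1-T)$ in
$[0,(J+\frac12)\gamma]$ is discrete and lies in
$\bigcup_{j\le J}[j\gamma-\epsilon,j\gamma+\epsilon]$, and the $j$-th interval
contains exactly $p_j$ eigenvalues counted with multiplicity. In particular the
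spectral gap of $T$ satisfies $g_L\sim4\pi^2D(\rho)/(NL^2)$.
\end{thm}

Our main result gives the running time of the algorithm.

\begin{thm}\label{th:cutoff}
Suppose that Assumptions \ref{hyp1} and \ref{hyp2} hold, and let
$$
n_L=\frac{NL^2\log N}{8\pi^2D(\rho)}\sim\frac{\log N}{2g_L}.
$$
Then for every $\epsilon\in]0,1[$,
$$
\sup_{\eta\in\Omega}\Vert t^n(\eta,\cdot)-\mu\Vert_{TV}\longrightarrow
\begin{cases}1&\text{if }n\le(1-\epsilon)n_L,\\
0&\text{if }n\ge(1+\epsilon)n_L.\end{cases}
$$
\end{thm}

The supremum is over all configurations, including those where all the spheres
form a single close packed cluster. Cutoff is known for some conservative
systems, notably the exclusion process on the circle \cite{La} and on tori of
any dimension \cite{HKS}. There the mean density solves a closed linear
equation. Here there is no such equation, the equilibrium measure is not a
product, and jump rates can vanish. Let us also state the limits of the result.
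The spheres are unlabelled, and we estimate neither $\rho_0$ nor the cutoff
window. Some relation between step and density is necessary, since there are
sparse configurations in which no short move is possible \cite{HN}, but we do
not claim that the value $2$ is optimal.

The proof uses the non-gradient method of Varadhan \cite{Va,VY} and a two-scale
decomposition of entropy in the spirit of \cite{GOVW}. A difficulty specific to
hard spheres is that, even after smoothing, a packed cluster stores an entropy
of order $N\log N$. Entropy dissipation alone would let it survive for a time
comparable to $n_L$. We show that it melts in time $o(n_L)$, by testing the
dynamics against functions of the density which are affine outside the low
density range. In Section \ref{sec2} we compare short and long jumps and prove
entropy inequalities. In Section \ref{sec3} we study the empirical density under
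laws with a given Dirichlet form. Theorems \ref{th:spec} and \ref{th:cutoff} are
proved in Sections \ref{sec4} and \ref{sec5}. The appendix contains the
construction of the corrector and the proof of Proposition \ref{prop:D}.

We end with some notation. We write $\nu(F)=\int Fd\nu$ and
$Q_r(z)=z+[-r,r]^d$. The concentric dilation of a cube $Q$ is $CQ$, and $n_S$ is
the number of points in $S$. Constants $C,c>0$ depend on $d,h,\rho$; constants
$C'$ may also depend on auxiliary objects chosen independently of $L$. We fix a
small $\rho_2=\rho_2(d)$, then $\rho_1=\rho_2/100$, then $\rho_0\ll\rho_1$. A
cube of side larger than a suitable dimensional constant is \emph{dilute} if
$n_Q\le\rho_2|Q|$; at least half of it is then vacant. Let $\psi$ be a smooth
radial probability density supported in $B(0,1/4)$, and
$$
\psi_r=r^{-d}\psi(\cdot/r),\qquad m_r(z)=\sum_{x\in\eta}\psi_r(z-x),\qquad
q=e^{\sqrt{\log L}} .
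$$
Thus $q$ exceeds every power of $\log L$, and $q^C=L^{o(1)}$. We set
$$
Z(\eta)=|\{z,\ m_q(z)>\rho_1\}|,\qquad A_*=N(\log N)^{-d-1}.
$$
For $k\in\Z^d\setminus\{0\}$ let $e_k(x)=\cos(2\pi k\cdot x)+\sin(2\pi k\cdot x)$
and $X_k=L^{-d/2}\sum_{x\in\eta}e_k(x/L)$. All estimates are meant for $L$ large.

\section{Rough estimates}\label{sec2}

\subsection{Comparison of Dirichlet forms}

Given a cube $Q$, let $\mu_Q$ be the uniform law on the configurations having a
prescribed $n_Q$ and a prescribed restriction to $Q^c$. A law $\nu$ is
\emph{Gibbsian} if the $\mu_Q$ are its conditional laws. This is the case for
$\mu$, for $\pi_\rho$, and for $\mu_Q$ inside $Q$.

A \emph{jump} is a triple $b=(\xi,x,y)$ with $x,y\in\vvv(\xi)$. It is
\emph{short} if $|x-y|<h$. We denote its midpoint by $z_b$ and put
$\partial F(b)=F(\xi+y)-F(\xi+x)$. For $\nu$ Gibbsian, the measure
$$
\int\phi\,d\nu^\sharp=\frac12\nu\Big(\sum_{x\in\eta}\int_{\vvv(\eta-x)}
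\phi(\eta-x,x,y)dy\Big)
$$
is symmetric in $(x,y)$. We define
$$
\eee_S(F)=\int_{x,y\in S}k_h(x-y)(\partial F)^2d\nu^\sharp,\qquad
\kkk_S(F)=\int_{x,y\in S}(\partial F)^2d\nu^\sharp .
$$
For $\nu=\mu$ and $S=\Pi_L$ we write $\eee$, so that
$\eee(F,G)=-\mu(F\LL G)$. For a probability density $f$ with respect to $\mu$,
we put $I(f)=\eee(\sqrt f)$ and $H(f)=\mu(f\log f)$. The next lemma is the only
place where $h>2$ is used.

\begin{lem}\label{lem:path}
Let $r\ge1$. To each jump $b$ of length at most $r$ one can attach a random
sequence $(b_i)$ of at most $Cr$ short jumps, located in $B(x,Cr)$ and leading
from $\xi+x$ to $\xi+y$, such that for $\nu$ Gibbsian and $\phi\ge0$,
$$
\int_{|x-y|\le r}\Eb\sum_i\phi(b_i)\,d\nu^\sharp(b)
\le Cr^{d+1}\int\phi\,d\nu^\sharp .
$$
Consequently, for any cube $Q$ of side $r$,
\begin{equation}\label{long}
\kkk_Q(F)\le Cr^{d+2}\eee_{CQ}(F).
\end{equation}
\end{lem}

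\begin{proof}
We first obtain the lemma with $Cr^C$ in place of $Cr^{d+1}$. Fix $s\in]0,1[$
with $2+2s<h$, and let $b$ be a jump which is not short. If $\xi$ has a point
$x'$ in $B(z_b,1+s)$, we move $x'$ to $y$ and then $x$ to $x'$. This is allowed
because $|x-y|\ge1$. Otherwise $B(z_b,s)$ is vacant, and we move $x$ to a
uniform point $x'$ of this ball and then to $y$. Given the first of the two new
jumps, the remaining end of $b$ ranges over a bounded number of points of the
configuration, or over a set of bounded volume. Hence the image of $\nu^\sharp$
under this first jump is at most $C\nu^\sharp$. By symmetry the same holds for
the second one. After $n$ such subdivisions, all jumps are short or have length
at most $2+2s+2^{-n}r$. We can therefore stop when $2^n\le Cr$, with a total
factor $C^n\le Cr^C$.

We may now assume $|x-y|\ge12$. Divide $[x,y]$ into equal pieces of length
between $6$ and $12$, and center a ball of radius $2$ at each interior division
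point. In each ball independently we select at most one \emph{site}: each point
of $\eta=\xi+x$ with probability $c_0$, or a vacant point with density $c_0$.
Here $c_0$ is small enough for the total probability to be at most $1$. A ball
without points contains a vacant unit ball, so a site is selected with
probability at least some $c_1>0$. We also count $x$ and $y$ as sites. The
exchange of the occupation numbers of $x$ and $y$ is a product of exchanges
between consecutive sites, each pair being used at most twice. Each exchange is
trivial or is a jump, and we decompose these jumps as in the first step. This
gives at most $Cr$ short jumps.

Consider the following measure on $(\eta,\text{sites})$. The law of $\eta$ is
$\nu$; each of $x,y$ is summed over $\eta$ or integrated over $\vvv(\eta)$, with
$12\le|x-y|\le r$; the other sites are selected as above. This measure is
invariant under permutations of the occupation numbers of the sites. Indeed, let
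$\zeta$ be the set of points of $\eta$ which are not sites. The sites are at
mutual distances at least $2$, so the only constraint is that they belong to
$\vvv(\zeta)$. Each interior site has weight $c_0$, occupied or not. Finally, the
probability that a ball has no site depends only on $\zeta$.

It is thus enough to bound the image of this measure under the jumps between
consecutive sites. If such a jump has length $t$, the balls in between have no
site, which has probability at most $Ce^{-ct}$. The pairs $(x,y)$ whose segment
passes within distance $2$ of a given point have mass at most $Cr^{d+1}$. So the
image is at most $Cr^{d+1}e^{-ct}\nu^\sharp$, and the factor $e^{-ct}$ absorbs
the loss $t^C$ of the first step. The Cauchy--Schwarz inequality along the path
gives \eqref{long}.
\end{proof}

\subsection{Equilibrium estimates}

For a function $Y$ on a probability space $(\cdot,\nu)$, let $\Vert Y\Vert_*$ be
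the least $s$ such that $\nu(e^{(Y-\nu Y)^2/s^2})\le2$. Recall that for any
probability density $f$,
\begin{equation}\label{transp}
\nu(f(Y-\nu Y)^2)\le\Vert Y\Vert_*^2(\Ent f+1),\qquad
(\nu(fY)-\nu Y)^2\le C\Vert Y\Vert_*^2\Ent f .
\end{equation}
For a function $\mathsf b$ of one point, put
$[\mathsf b]^2=\sup_\eta\sum_{x\in\eta}\mathsf b(x)^2$. Note that
$\int\mathsf b^2\le C[\mathsf b]^2$. The next proof is a version of the
martingale method of \cite{LY}.

\begin{lem}\label{lem:tens}
Consider cubes of large volume $V$ from a cubic tiling, a fixed configuration of
obstacles, and $n\le\rho_2^2V^2$ labelled points, $x_i$ being confined to a cube
$Q(i)$. Assume that each $Q(i)$ is dilute, obstacles included. Let $\nu$ be the
uniform law on admissible positions and $\Ent_i$ the entropy in $x_i$ given the
other points. Then
\begin{equation}\label{tens}
\Ent_\nu f\le4\sum_i\nu(\Ent_if).
\end{equation}
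If moving one point from $x$ to $x'$ changes $Y$ by at most
$\mathsf b(x)+\mathsf b(x')$, then
\begin{equation}\label{conc}
\Vert Y\Vert_*\le C[\mathsf b].
\end{equation}
\end{lem}

\begin{proof}
Constants in this proof depend only on $d$. Conditional densities of a point are
at most $2/V$. If $Y'$ is obtained by resampling $x_i$, then $\Ent_ie^{tY}$ is
at most the conditional mean of $t^2e^{tY}(Y-Y')^2$. Hence \eqref{tens} implies
$\Ent e^{tY}\le Ct^2[\mathsf b]^2\nu(e^{tY})$, and \eqref{conc} follows by
Herbst's argument.

We prove \eqref{tens} by induction on $n$. Let $\bn$ be the list of the numbers
of labelled points in the cubes and $n_*$ its maximum. Let $K(\bn)$ be the best
constant not smaller than $2$ which is valid in \eqref{tens} for all allowed
obstacles. Let $f$ be a bounded density and $E_i=\nu(\Ent_if)$. Denote by
$\nu_k$, $\alpha_k$ and $\tilde\alpha_k$ the laws of $x_k$ under $\nu$, under
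$f\nu$, and under $f\nu$ followed by a resampling of $x_k$. The relative entropy
satisfies $H(\alpha_k|\tilde\alpha_k)\le E_k$. The entropy inequality applied to
$\log(d\tilde\alpha_k/d\nu_k)$ then gives
\begin{equation}\label{marg}
H(\alpha_k|\nu_k)\le2E_k+\delta_k,\qquad
\delta_k=\Var_{\nu_k}(d\tilde\alpha_k/d\nu_k).
\end{equation}

By duality, $\sum\delta_k$ is the supremum of $(\nu(fY)-\nu Y)^2$ over the
functions $Y=\sum_k\nu(a_k(x_k)\,|\,x_i,i\ne k)$ with $\sum\nu_k(a_k^2)\le1$. We
take $a_k=0$ outside the part of $Q(k)$ left vacant by the obstacles. On this
part $\nu_k$ has density at least $1/(2V)$, since a given position is blocked by
another point with probability at most $C\rho_2$. Adding a point $x$ to the
environment of $x_k$ changes the $k$-th term of $Y$ by at most
$$
\mathsf b_k(x)=\frac CV\int_{B(x,1)}|a_k|
+\frac C{V^2}\one_{d(x,Q(k))\le1}\int|a_k| .
$$
One has $[\mathsf b_k]^2\le C\nu_k(a_k^2)/V$, and at most $2^dn_*$ of these
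functions are nonzero at any $x$. So $\mathsf b=\sum\mathsf b_k$ satisfies
$[\mathsf b]^2\le Cn_*/V$. Erasing $x_1$ from all the environments changes $Y$
by at most $[\mathsf b]$ and yields a function of $x_2,\dots,x_n$. Their law has
density at most $2$ with respect to the system without $x_1$, for which
\eqref{conc} is known. Thus $\Vert Y\Vert_*^2\le Cn_*/V$, and \eqref{transp}
gives $\sum\delta_k\le C(n_*/V)\Ent f$.

Let $\bn^k$ be the list $\bn$ with $x_k$ removed. Conditioning on $x_k$ turns it
into an obstacle, so
$\Ent f\le H(\alpha_k|\nu_k)+K(\bn^k)\sum_{i\ne k}E_i$. Summing over $k$ and
using \eqref{marg} and $2\le K(\bn^k)\le4$, we get
$$
K(\bn)\le\frac1n\sum_kK(\bn^k)+\frac{Cn_*}{nV}.
$$
We iterate this inequality, removing the points in random order. When $j$ points
remain, the variances of the occupation numbers have sum at most $j$, so their
maximum has mean at most $jn_*/n+\sqrt j$. Hence
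$K(\bn)\le2+C(n_*+2\sqrt n)/V\le2+3C\rho_2\le4$.
\end{proof}

The lemma applies to $\mu$, and to $\mu_Q$ if $Q$ is dilute. Linearizing
\eqref{tens} gives
\begin{equation}\label{poinc}
\Var_{\mu_Q}F\le C|Q|^{-1}\kkk_Q(F)\quad\text{if $Q$ is dilute}.
\end{equation}
If $\nu$ is one of these laws or $\pi_{\bar\rho}$, and has density $\bar\rho$,
the bound on conditional densities or \eqref{GNZ} gives
\begin{equation}\label{poisson}
\nu(2^{n_S})\le e^{2\bar\rho|S|}
\end{equation}
(with $S\subset Q$ in the case of $\mu_Q$).

\begin{lem}\label{lem:equiv}
Let $Q$ be dilute cubes with arbitrary exterior configurations, such that
$n_Q/|Q|\to\bar\rho$ and $d(z,Q^c)\to\infty$. Then
$\mu_Q(u\circ\tau_z)\to\pi_{\bar\rho}(u)$ for every bounded local $u$. Likewise
$\mu(u)\to\pi_\rho(u)$.
\end{lem}

\begin{proof}
Let $v=|Q\cap\vvv|$. Passing to a subsequence, we assume that
$n_Q/\mu_Q(v)\to\lambda\le2\rho_2$. The laws seen from $z$ have locally bounded
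densities, so they are relatively compact for convergence on bounded local
functions. Let $\Phi$ be bounded and localized near $z$. Resampling one point
gives
$$
\mu_Q\sum_{x\in\eta}\Phi(x,\eta-x)
=\mu_Q\sum_{x'\in\eta\cap Q}\frac1{v(\eta-x')}
\int_{\vvv(\eta-x')}\Phi(x,\eta-x')dx .
$$
Removing $x'$ changes $v$ by $O(1)$, and changes the integral only for a bounded
number of $x'$. Moreover $\Var v\le C|Q|$ by \eqref{conc}. So every limit
satisfies \eqref{GNZ} with this $\lambda$, whatever the choice of $z$. Averaging
over $z$ shows that its density is $\bar\rho$. The proof for $\mu$ is the same.
\end{proof}

Fix $M\in\N^*$ and cut $\Pi_L$ into $M^d$ equal \emph{blocks} $Q^a$. Let
$\bn=(n_a)$ be their occupation numbers and
$\mathbf y=N^{-1/2}(n_a-NM^{-d})_a$. We call $\bn$ \emph{typical} if all blocks
have density in $[\rho/2,2\rho]$. By \eqref{conc} this fails with probability at
most $e^{-N/C'}$.

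\begin{lem}\label{lem:block}
For typical $\bn$, one has
$|\log(N^{(M^d-1)/2}\mu(\bn))|\le C'(1+|\mathbf y|^2)$.
\end{lem}

\begin{proof}
Let $v_a=|Q^a\cap\vvv|$, and let $\bar v_a(\bn)$ be its mean when the occupation
numbers are $\bn$, of arbitrary sum. Adding a point to $Q^{a'}$ reweights the
law of the other points by $v_{a'}/\bar v_{a'}$. By \eqref{conc}, it changes
$\bar v_a$ by $\Cov(v_a,v_{a'})/\bar v_{a'}+O(1)=O(1)$. For a constant list
$\bn$ all $\bar v_a$ are equal. Therefore, if $\bn$ has sum $N-1$,
$$
\log\frac{\mu(\bn+\one_a)}{\mu(\bn+\one_{a'})}
=\log\frac{\bar v_a(\bn)(n_{a'}+1)}{\bar v_{a'}(\bn)(n_a+1)}
=O\Big(\frac{1+|\mathbf y|}{\sqrt N}\Big).
$$
Summing along a path to a nearly constant list, we see that $\log\mu(\bn)$ is
constant up to $O(1+|\mathbf y|^2)$. The constant is identified by the tightness
of $\mathbf y$.
\end{proof}

\subsection{Reduction to regular densities}

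We label the points at random, and so identify functions on $\Omega$ with
symmetric functions. A family of densities $f$ is \emph{regular} if there is
$C_0$ such that $f\le e^{C_0N\log N}$, and such that
$\mu(f\one_E)\le C_0N^{-10}$ whenever all the sections of $E$ in one given
variable $x_i$ have volume at most $N^{-C_0}$.

Cut $\Pi_L$ into cubic cells of side $\varepsilon\in[N^{-60},2N^{-60}]$. A law
is \emph{cellular} if it is a mixture of laws obtained by putting one uniform
point in each of $N$ cells at mutual distances at least $1$.

\begin{lem}\label{lem:cell}
i) Let $f_n$ be the density at step $n\le N^3$ of the chain started from a
cellular law. Densities bounded by $N^{10}$ times a convex combination of the
$f_n$ are regular, with $C_0$ depending only on $d$.

ii) It suffices to prove the upper bound in Theorem \ref{th:cutoff} uniformly
over cellular initial laws.
\end{lem}

\begin{proof}
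The bound $f_n\le(L/\varepsilon)^{dN}$ holds for $n=0$ and is preserved by $T$.
We generate each step from a label $i$ and $N^2$ independent uniform points of
$\Pi_L$, the proposal being the first of them which lies in $B(x_i,h)$. The
probability that there is none is exponentially small. At most $N^6$ points are
involved, including the initial ones. Outside an event of probability $N^{-40}$
which depends only on the cells of these points, no distance between a new point
and another point is within $N^{-54}$ of $1$ or of $h$. All the decisions are
then determined by the labels and the cells. Given these data the points are
uniform in their cells, which proves i).

Given $\eta\in\Omega$, dilate the torus and $\eta$ by the factor $1+N^{-55}$,
and resample each point uniformly in its cell. This is a cellular law on a torus
which still satisfies Assumption \ref{hyp2}; let $\mu'$ be its equilibrium
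measure. Run the two chains with the same labels and the same new points, up to
dilation. As above, with probability $1-o(1)$ they take the same decisions, so
they agree as soon as every sphere has moved. If the second chain is within
$o(1)$ of $\mu'$ at step $n$, then every sphere has moved with probability
$1-o(1)$, because the initial cells are all empty with $\mu'$-probability
$1-o(1)$. Hence all the laws $t^n(\eta,\cdot)$ are within $o(1)$ of one and the
same measure, and so is their average $\mu$.
\end{proof}

\subsection{Entropy inequalities}

\begin{lem}\label{lem:ent}
Let $f$ be regular. Then
\begin{equation}\label{lsi}
H(f)\le CL^2I(f)+C\log N\,\mu(fZ)+C/N .
\end{equation}
If moreover $f\le e^{3A_*}$, the term containing $Z$ can be omitted. In that
case, for each $\delta>0$ there are a finite set $\jjj$ and a constant $C'$ such
that
\begin{equation}\label{twoscale}
H(f)\le\delta L^2I(f)+C'\sum_{k\in\jjj}\mu(fX_k^2)+C'\log N .
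\end{equation}
\end{lem}

\begin{proof}
Fix $M$ and let $\Ent_i$ be the entropy in $x_i$ given the other points $\xi$
and the block of $x_i$. Subdivide the blocks dyadically down to a side
$R\asymp L/\log L$. Let $Z'(\eta)$ be the volume of the union of the dyadic
cubes which are not dilute. In such a cube the bounded function $m_q$ has mean
at least $\rho_2/2$, hence $Z'\le CZ$. We claim that
\begin{equation}\label{onept}
\sum_i\mu(\Ent_if)\le CM^{-2}L^2I(f)+C\log N\,\mu(fZ')+N^{-1}.
\end{equation}

Fix $i$ and $\xi$. For a dyadic cube $S$, let $P_S$ be the uniform law on
$S\cap\vvv(\xi)$ and $f_S=P_Sf$. Starting from the block, we subdivide $S$ as
long as it has children and they are all dilute for $\xi$. The chain rule writes
$\Ent_if$ as a weighted sum of one term for each subdivided cube, namely the
entropy of the means on its children, and of $\Ent_{P_S}f$ for each final cube.
We use the inequality
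$$
s\log s-s+1\le C\log K\,(\sqrt s-1)^2,\qquad0\le s\le K,\ K\ge2 .
$$
In a subdivided cube the means on the children are at most $2^{d+1}f_S$. By
convexity, the corresponding term is at most $C\Var_{P_S}\sqrt f$. In a final
cube we take $K=L^dN^{C_0}$ and obtain
$$
\Ent_{P_S}f\le C\log N\Var_{P_S}\sqrt f+P_S(\one_Ef\log(f/f_S)),\qquad
E=\{f>Kf_S\}.
$$
The sections of $E$ have volume at most $N^{-C_0}$. By regularity, the last term
contributes at most $N^{-3}$ after integration (distinguish $f_S\ge e^{-N}$ and
$f_S<e^{-N}$).

If a final cube has a child which is not dilute, we bound the variance by $f_S$.
The number of $i$ such that $x_i$ lies in such a cube is at most $CZ'$, and this
gives the second term of \eqref{onept}. All the other cubes are dilute. By
\eqref{long}, the variances on those of side $r$ contribute at most $Cr^2I(f)$
after summation over $i$. Since $R^2\log N\le M^{-2}L^2$, the sum over dyadic
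$r$ gives \eqref{onept}.

With $M=1$, \eqref{tens} and \eqref{onept} prove \eqref{lsi}. By
\eqref{poisson}, $\mu(Z'>0)\le e^{-cR^d}$. So $\mu(fZ')\le N^{-2}$ if
$f\le e^{3A_*}$, and atypical $\bn$ are then negligible too. We condition on
$\bn$, and use \eqref{tens} and \eqref{onept} for the conditional entropy and
Lemma \ref{lem:block} for the entropy of $\bn$. This yields
$$
H(f)\le CM^{-2}L^2I(f)+C'\mu(f|\mathbf y|^2)+C'\log N .
$$
Write the indicator of each block as a trigonometric polynomial in $x/L$ plus a
piecewise continuous remainder of $L^2$ norm at most $\epsilon$. By
\eqref{conc} and \eqref{transp}, the remainders contribute at most
$CM^d\epsilon^2(H(f)+1)$ to $\mu(f|\mathbf y|^2)$. We get \eqref{twoscale} by
taking $M$ large and then $\epsilon$ small.
\end{proof}

\section{Regularity of the empirical density}\label{sec3}

Let $\Theta$ be smooth, with $0\le\Theta'\le1$, $\Theta(s)=s$ for $s\le\rho_1$
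and $\Theta'(s)=0$ for $s\ge2\rho_1$. We work with the truncated density
$w=\Theta(m_q)$.

\subsection{The case of a single cube}

The first lemma uses the cluster reflection of Dress and Krauth \cite{DK}.

\begin{lem}\label{lem:refl}
If $Q=Q_r(z)$ is dilute, $1\le s\le r$ and $|\phi|\le1$, then
$$
|\mu_Q(\phi(m_r(z))\nabla m_s(z))|\le Ce^{-cr}.
$$
\end{lem}

\begin{proof}
Take $z=0$, and link two points when $|x_i+x_j|<1$. Suppose that the connected
component of $x_i$ lies in $B(0,r-2)$. Changing the sign of all its points gives
an admissible configuration with the same components. This is a measure
preserving involution which preserves $m_r(0)$ and changes the sign of
$\nabla\psi_s(-x_i)$. If $|x_i|\le r/4$ and the component leaves $B(0,r-2)$,
there is a self-avoiding path of $j=\lceil r/2\rceil$ links starting from $x_i$.
This has probability at most $(C\rho_2)^j$. We conclude by summing over $i$.
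\end{proof}

From now on $Q=Q_q(z)$, with arbitrary $n_Q$ and exterior configuration. We put
$\ddd_Q=\eee_Q+q^{-d-2}\kkk_Q$, both forms being computed with $\mu_Q$. By
\eqref{poinc} and \eqref{long},
\begin{equation}\label{DQ}
\begin{gathered}
\Var_{\mu_Q}F\le Cq^2\ddd_Q(F)\quad\text{if $Q$ is dilute},\\
\int_{\Pi_L}\mu(\ddd_{Q_q(z)}(F))dz\le Cq^d\eee(F).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:interface}
If $Q$ is not dilute, then
$$
\mu_Q(F^2\one_{m_q(z)\le2\rho_1})\le q^C\ddd_Q(F)+e^{-cq}\mu_Q(F^2).
$$
\end{lem}

\begin{proof}
Let $\LL_Q$ be the generator associated with $\kkk_Q$. Put
$\phi=|Q|\psi_q(z-\cdot)$ and $Y=\exp(c_0|Q|(3\rho_1-m_q(z)))$, where
$c_0\Vert\phi\Vert_\infty=1/2$. If $m_q(z)\le4\rho_1$, the integral of $\phi$ on
the vacant set is at least $|Q|/2$. Hence
$$
\frac{\LL_QY}Y\le c_0\sum_{x\in\eta\cap Q}\int_{Q\cap\vvv(\eta-x)}
\Big(2\phi(x)-\frac{\phi(y)}2\Big)dy
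\le c_0|Q|^2\Big(8\rho_1-\frac{\rho_2}4\Big)\le-2 .
$$
So $W=-\LL_QY/(1+Y)$ is at least $1$ if $m_q(z)\le2\rho_1$, is nonnegative if
$m_q(z)\le4\rho_1$, and is at least $-e^{-cq}$ everywhere. Reversibility implies
$\mu_Q(F^2W)\le\kkk_Q(F)$.
\end{proof}

Let $u$ be bounded and local with values in $\R^d$, and let $\varphi$ be a
compactly supported probability density. We define the corrected displacement
$\omega(b)=y-x+\partial\Sigma u(b)$ and the current
$$
J_z(\eta)=-\sum_{x\in\eta}\int_{\vvv(\eta-x)}k_h(y-x)\,
(\psi_q*\varphi)(z_b-z)\,\omega(b)\,dy,\qquad b=(\eta-x,x,y).
$$
Since $\omega$ is antisymmetric,
\begin{equation}\label{current}
\mu_Q(FJ_z)=\int k_h\,(\psi_q*\varphi)(z_b-z)\,\omega\,\partial F\,d\mu_Q^\sharp .
\end{equation}
The following form of Fick's law is proved in the appendix. The scalar product
$\langle\cdot,\cdot\rangle$ is that of the quadratic form appearing in
\eqref{sigma}, at density $\bar\rho$.

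\begin{prop}\label{prop:fick}
Let $\bar\rho\in]0,4\rho_0]$ and $\epsilon>0$. There exist $u$, $\varphi$ and
$\theta\in]0,\rho_0/2[$ such that
$|\langle\omega^i,\omega^j\rangle-\sigma(\bar\rho)\delta_{ij}|\le\epsilon$ and
such that, for $q$ large and $|n_Q/|Q|-\bar\rho|\le2\theta$, every $F$ satisfies
$$
|\mu_Q(FJ_z)-D(\bar\rho)\Cov_{\mu_Q}(F,\nabla m_q(z))|
\le\epsilon q^{-d/2}\ddd_Q(F)^{1/2}.
$$
\end{prop}

We call $(u,\varphi,\theta)$ an \emph{$\epsilon$-corrector at $\bar\rho$}, and
we let $O_z$ be the indicator of $\{|m_q(z)-\bar\rho|>\theta\}$.

\begin{lem}\label{lem:cube}
Let $f\ge0$, $\ddd=\ddd_Q(\sqrt f)$ and $R_Q=q^C\ddd+e^{-cq}\mu_Q(f)$. For every
value of $n_Q$,
\begin{align}
\mu_Q(f|\nabla w(z)|)&\le Cq^{-1-d/2}\mu_Q(f)+R_Q,\label{c1}\\
|\mu_Q(f\nabla w(z))|&\le Cq^{-d/2}(\ddd\,\mu_Q(f))^{1/2}+R_Q,\label{c2}
\end{align}
and
\begin{multline}\label{c3}
|\mu_Q(f(J_z-D(\bar\rho)\nabla w(z)))|\\
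\le q^{-d/2}\ddd^{1/2}\big(4\epsilon\mu_Q(f)^{1/2}+C'\mu_Q(fO_z)^{1/2}\big)+R_Q .
\end{multline}
\end{lem}

\begin{proof}
Let $F=\sqrt f$. For any $W$,
\begin{equation}\label{expand}
|\mu_Q(fW)|\le\mu_Q(f)|\mu_QW|+2\mu_Q(f)^{1/2}|\Cov(F,W)|
+\Vert W\Vert_\infty\Var F .
\end{equation}
If $Q$ is dilute, Lemma \ref{lem:refl} and \eqref{conc} give
$|\mu_Q\nabla w|\le Ce^{-cq}$ and
$\mu_Q|\nabla w|^2\le\mu_Q|\nabla m_q|^2\le Cq^{-d-2}$. With \eqref{DQ}, this
proves \eqref{c2}, and also \eqref{c1} because
$f\le2\mu_Q(f)+2(F-\mu_QF)^2$. If $Q$ is not dilute, both estimates follow from
Lemma \ref{lem:interface}.

Let $W=J_z-D(\bar\rho)\nabla w(z)$. If $|n_Q/|Q|-\bar\rho|\le2\theta$, then by
\eqref{conc} one has $\nabla w(z)=\nabla m_q(z)$ outside an event of probability
$e^{-cq}$. Hence
\begin{equation}\label{lin}
|\Cov(F,W)|\le2\epsilon q^{-d/2}\ddd_Q(F)^{1/2},\qquad|\mu_QW|\le Ce^{-cq},
\end{equation}
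and \eqref{expand} gives \eqref{c3}. Otherwise, \eqref{current} and \eqref{c2}
bound $|\mu_Q(fW)|$ by $C'q^{-d/2}(\ddd\,\mu_Qf)^{1/2}+R_Q$. It is then enough
to see that $\mu_Q(f)\le2\mu_Q(fO_z)+q^C\ddd$. If $Q$ is not dilute this follows
from Lemma \ref{lem:interface}. If $Q$ is dilute, then $\mu_Q(O_z)\to1$ by Lemma
\ref{lem:equiv} and \eqref{conc}, and we use again
$f\le2\mu_Q(f)+2(F-\mu_QF)^2$.
\end{proof}

\subsection{The general case}

Let $f$ be a density on $\Omega$ and $I=I(f)$. For a function $a(\eta,z)$ we
write $\Vert a\Vert_f^2=\mu(f\int_{\Pi_L}|a|^2dz)$.

\begin{lem}\label{lem:H1}
If $L/\log L\le R\le L$, the function $w_R=\psi_R*w$ satisfies
$$
\Vert\nabla w_R\Vert_f^2+R^{-2}\Vert w-w_R\Vert_f^2\le CI+q^{-1/2}L^{d-2}.
$$
\end{lem}

\begin{proof}
Let $|v|\le R/4$ and $\Delta(z)=w(z+v)-w(z)$. We write
$$
\Delta(z)^2=\Delta(z)\int_0^1v\cdot\nabla w(z+tv)dt .
$$
If $z+tv$ is at distance at least $Cq$ from $z$ and $z+v$, then $\Delta(z)$ does
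not depend on the points of $Q_q(z+tv)$, and we apply \eqref{c2} in this cube.
On the rest of the segment we apply \eqref{c1}. By \eqref{DQ},
$$
\Vert\Delta\Vert_f^2\le CR\,I^{1/2}\Vert\Delta\Vert_f+q^CLI+Cq^{-1}L^d .
$$
Thus $\Vert\Delta\Vert_f^2\le CR^2I+Cq^{-1}L^d$. It remains to integrate
$\Delta$ in $v$ against $\psi_R$ and $\nabla\psi_R$.
\end{proof}

\begin{lem}\label{lem:drift}
Fix finitely many $\epsilon$-correctors at densities $\bar\rho_i$, with
associated $\omega_i$ and $O^i$. Let $a_i(\eta,z)$ be vector fields with
$a_i=O(L^{-1})$ and $\nabla_za_i=O(L^{-2})$, which vary by $O(q^CL^{-d-2})$ when
the points of $Q_q(z)$ are rearranged. Suppose that for short jumps $b$ starting
from $\eta$,
$$
\partial\Phi(b)=\sum_ia_i(\eta,z_b)\cdot\omega_i(b)+O(qL^{-2}).
$$
Then, with $C$ independent of the correctors,
\begin{multline*}
\Big|\mu\Big(f\Big(\LL\Phi+\sum_iD(\bar\rho_i)\int a_i\cdot\nabla w\Big)\Big)\Big|
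\le I^{1/2}\Big(C\epsilon\Big\Vert\sum_i|a_i|\Big\Vert_f
+C'\sum_i\Vert a_iO^i\Vert_f\Big)\\
+q^C\big(L^{-1}I+L^{d/2-2}I^{1/2}+L^{-2}\big).
\end{multline*}
The constant $C'$ depends only on the correctors.
\end{lem}

\begin{proof}
One has $\mu(f\LL\Phi)=-\int k_h\,\partial f\,\partial\Phi\,d\mu^\sharp$ and
$\int k_h|\partial f|d\mu^\sharp\le C(NI)^{1/2}$. Let
$\bar a_i(z)=\mu_{Q_q(z)}(a_i(\cdot,z))$. Up to $O(qL^{-2})$, we may replace
$a_i(\eta,z_b)$ by $\int(\psi_q*\varphi_i)(z_b-z)\bar a_i(z)dz$. By
\eqref{current},
$$
\mu(f\LL\Phi)=-\sum_i\int\mu\big(\bar a_i(z)\cdot\mu_{Q_q(z)}(fJ^i_z)\big)dz
+O(qL^{d/2-2}I^{1/2}).
$$
We apply \eqref{c3} and sum over $i$. We then use the Cauchy--Schwarz inequality
and \eqref{DQ}. Finally we replace $\bar a_i$ by $a_i$, at a cost
$O(q^CL^{-2})$ in the main term and $O(I^{1/2}L^{-2})$ in the other ones.
\end{proof}

The functions $\Phi$ will be built from the corrected linear statistics
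$$
S_u(G)=\sum_{x\in\eta}G(x)+\int\nabla G(z)\cdot u(\tau_z\eta)dz .
$$
By Taylor's formula, short jumps satisfy
\begin{equation}\label{taylor}
\partial S_u(G)(b)=\nabla G(z_b)\cdot\omega(b)+O(\Vert\nabla^2G\Vert_\infty).
\end{equation}

\subsection{Melting of dense clusters}

We have no information on the current where the density is high. We avoid these
regions by using nonlinear functions of the density, as one does for
renormalized solutions \cite{DL}.

\begin{prop}\label{prop:melt}
Let $f=f_L$ be densities with $I(f)=O(L^{d-2})$. Suppose that
$\mu(f\LL\Phi)=o(L^{d-2})$ for every family $\Phi=O(L^d)$ such that
$\partial\Phi=O(L^{-1})$ on short jumps. Then $\mu(fZ)=o(N)$.
\end{prop}

\begin{proof}
In this proof constants may depend on the bound for $L^{2-d}I$. Let
$\kappa=1+1/d$ and let $K$ be a large integer. For $\ell=2^{-j}L$ with
$K\le j<2K$, define
$$
s_\ell(z)=\inf_{t\in\R}\Big(\frac1{|B(z,\ell)|}
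\int_{B(z,\ell)}|w-t|^\kappa\Big)^{1/\kappa},\qquad
B_\ell=\ell^{-2}\mu\Big(f\int s_\ell^{\kappa+1}\Big).
$$
Let $R=2^{-2K}L$ and let $\mathcal M$ be the maximal function of $|\nabla w_R|$.
By the Sobolev--Poincar\'e inequality, $s_\ell$ is at most
$C\min(1,\ell\mathcal M)$ plus the quadratic mean of $w-w_R$ on $B(z,\ell)$.
Since $\kappa+1>2$, one has
$\sum_\ell\ell^{-2}\min(1,\ell\mathcal M)^{\kappa+1}\le C\mathcal M^2$. The
maximal theorem and Lemma \ref{lem:H1} give $\sum_\ell B_\ell\le CL^{d-2}$. We
choose $\ell$ such that
\begin{equation}\label{goodscale}
B_\ell\le CK^{-1}L^{d-2},
\end{equation}
and we put $\bar m=\psi_\ell*m_q$ and $s=s_\ell$.

Suppose that $|\bar m(z)-\bar\rho|\le\theta/2$, where $\bar\rho\le4\rho_0$ and
$\theta\le\rho_0$. We claim that
\begin{equation}\label{off}
|B(z,\ell)\cap\{|m_q-\bar\rho|>\theta\}|\le C_\theta\,s(z)^\kappa\ell^d .
\end{equation}
We may assume that $s(z)$ is small. Let $t$ realize the infimum. Since
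$w\le m_q$, we have $t\le\bar m(z)+O(s)\le\rho_1/2$. So $\{m_q>\rho_1\}$ occupies
a fraction $O(s^\kappa)$ of the ball, and $\bar m(z)=t+O(s)$. It follows that
$|w-t|\ge\theta/4$ on the set in \eqref{off}, which proves the claim. At such a
point $z$ we deduce
\begin{equation}\label{comm}
\ell|\nabla\bar m-\nabla\psi_\ell*w|\le C_\theta s^\kappa,\qquad
\ell|\nabla\bar m|\le C_\theta s .
\end{equation}

Fix a smooth $\beta$ such that $0\le\beta''\le1$, $\beta''=1$ near $\rho$ and
$\beta''=0$ outside $[\rho/2,2\rho]$. Let $\epsilon>0$. By compactness there are
finitely many $\epsilon$-correctors $(u_i,\varphi_i,\theta_i)$ at densities
$\bar\rho_i\in[\rho/2,2\rho]$, and smooth convex $\beta_i$, such that
$\beta''=\sum\beta_i''$ and $\beta_i''$ is supported within distance
$\theta_i/2$ of $\bar\rho_i$. These objects do not depend on $K$. Put
$$
\Phi=\sum_i\int\beta_i\big(S_{u_i}(\psi_\ell(z-\cdot))\big)dz,\qquad
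a_i=\psi_\ell*(\beta_i''(\bar m)\nabla\bar m).
$$
The argument of $\beta_i$ is $\bar m(z)+O(q/L)$. By \eqref{taylor}, the
hypotheses of Lemma \ref{lem:drift} are satisfied. Let
$G=\mu(f\int\beta''(\bar m)|\nabla\bar m|^2)$. Jensen's inequality gives
$\Vert\sum|a_i|\Vert_f^2\le G$ and, with \eqref{off} and \eqref{comm},
$\Vert a_iO^i\Vert_f^2\le C'B_\ell$. By \eqref{comm} and Proposition
\ref{prop:D},
$$
\sum_iD(\bar\rho_i)\mu\Big(f\int a_i\cdot\nabla w\Big)\ge cG-C'B_\ell .
$$
Here $C'$ does not depend on $K$. Since $\mu(f\LL\Phi)=o(L^{d-2})$, we obtain
$$
cG\le C\epsilon(IG)^{1/2}+C'(IB_\ell)^{1/2}+C'B_\ell+o(L^{d-2}),
$$
and therefore $G\le(C\epsilon^2+C'K^{-1/2})L^{d-2}$.

Let $\rho_L=N/L^d$, which is the spatial mean of $\bar m$. Since $\bar m$ is
bounded, the Poincar\'e inequality gives
$$
c\Vert\bar m-\rho_L\Vert_2^2\le\int(\bar m-\rho_L)\beta'(\bar m)
\le CL\Vert\bar m-\rho_L\Vert_2\Vert\nabla\beta'(\bar m)\Vert_2 .
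$$
So $\Vert\bar m-\rho_L\Vert_f^2\le CL^2G$. Finally \eqref{off} with
$\bar\rho=\rho_L$ and $\theta=\rho_0$ gives $Z\le C\int((\bar m-\rho_L)^2+s)$.
By \eqref{goodscale} and H\"older's inequality,
$$
N^{-1}\mu(fZ)\le C\epsilon^2+C'K^{-1/2}+CK^{-1/(\kappa+1)}.
$$
We let $L\to\infty$, then $K\to\infty$, then $\epsilon\to0$.
\end{proof}

When the Dirichlet form is small, Lemma \ref{lem:H1} is enough to control the
clusters. Recall that for any set $B$,
\begin{equation}\label{entset}
\mu(f\one_B)\log(1/\mu(B))\le H(f)+1 .
\end{equation}

\begin{lem}\label{lem:small}
Let $f$ be regular, with $I(f)\le\iota L^{d-2}$ and $\iota\ge(\log N)^{-d-3}$.
If $\mu(f\one_B)\ge1/2$, then
$\log(1/\mu(B))\le CN(\iota+\iota^{1+1/d}\log N)$.
\end{lem}

\begin{proof}
Let $\tilde Z=\int\vartheta(m_q)$, where $\vartheta$ is Lipschitz, equal to $0$
below $\rho_1/2$ and to $1$ above $\rho_1$, with values in $[0,1]$. The mean of
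$w$ is at most $\rho_0$. With $R=L/\log L$, the embedding
$H^1\subset L^{2+2/d}$ gives
$$
Z\le\tilde Z\le C\Vert w-w_R\Vert_2^2
+CL^d\big(L^{2-d}\Vert\nabla w_R\Vert_2^2\big)^{1+1/d}.
$$
By Lemma \ref{lem:H1} and Markov's inequality, with $f\mu$-probability at least
$3/4$ one has $\tilde Z\le Z_0:=CN(\iota^{1+1/d}+\iota/\log^2N)$. Let $f'$ be the
density proportional to $f\min(1,(2-\tilde Z/Z_0)_+)^2$. Then $f'\le2f$ is
regular, $\mu(f'\one_B)\ge1/4$ and $\mu(f'Z)\le2Z_0$. A jump changes $\tilde Z$
by at most $C$, so $I(f')\le CI(f)+CNZ_0^{-2}\le C\iota L^{d-2}$. We apply
\eqref{lsi} and \eqref{entset} to $f'$.
\end{proof}

\subsection{The linear regime}

Fix an $\epsilon$-corrector at $\rho$ and put
$\tilde X_k=L^{-d/2}S_u(e_k(\cdot/L))$. By translation invariance $X_k$ and
$\tilde X_k$ are centered under $\mu$. By \eqref{conc} and \eqref{taylor},
\begin{equation}\label{modes}
\Vert X_k\Vert_*\le C,\qquad\Vert\tilde X_k-X_k\Vert_*\le C'L^{-1},\qquad
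|\partial\tilde X_k|\le C'L^{-1-d/2},
\end{equation}
the last bound being for short jumps.

\begin{lem}\label{lem:linear}
If $f\le e^A$ with $1\le A\le3A_*$, then
$$
|\mu(f(L^2\LL\tilde X_k+\gamma|k|^2X_k))|
\le C_k\epsilon(LI^{1/2}+A^{1/2})+q^CL^{1-d/2}I .
$$
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:drift} to $\Phi=L^{d/2}\tilde X_k$ and
$a=L^{-1}\nabla e_k(\cdot/L)$. By \eqref{conc}, the function
$Y=\int\min(1,|m_q-\rho|)$ satisfies $\mu(Y)=o(N)$ and
$\Vert Y\Vert_*\le C\sqrt N$. Thus $\mu(fY)=o(N)$ and
$\Vert aO\Vert_f=o(L^{d/2-1})$. An integration by parts gives
$$
L^{2-d/2}D(\rho)\int a\cdot\nabla w
=\gamma|k|^2(1+O(q^2L^{-2}))X_k+O(L^{-d/2}Z),
$$
and $\mu(f|X_k|)\le CA^{1/2}$. As $A=o(N)$, it remains to show that
$\mu(fZ)\le CA$. Tile $\Pi_L$ by cubes of volume $V\asymp q^d$, and let $j$ be
the number of those with density larger than $10\rho_0$. Since
$\rho_0\ll\rho_1$, we have $Z\le CVj$. By \eqref{poisson}, $i$ given cubes all
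have such a density with probability at most $e^{-4\rho_0Vi}$. Hence
$\mu(e^{\rho_0Vj})\le2$, and the entropy inequality concludes.
\end{proof}

\section{Spectral analysis}\label{sec4}

We put $\Vert F\Vert_1^2=\mu(F^2)+L^2\eee(F)$. Let $\mathbf g$ be the law of
independent centered Gaussian variables $(x_k)_{k\ne0}$ of variance
$\chi=\chi(\rho)$, and let
$$
\aaa=\sum_{k\ne0}\gamma|k|^2(\chi\partial_{x_k}^2-x_k\partial_{x_k}).
$$
Products of Hermite polynomials show that $-\aaa$ has in $L^2(\mathbf g)$ the
eigenvalues $j\gamma$ with multiplicities $p_j$. We call \emph{test function} a
smooth compactly supported function of finitely many $x_k$. Test functions span
a core for $\aaa$.

\subsection{Weak convergence of Dirichlet forms}

\begin{lem}\label{lem:TI}
If adding or removing a point changes $Y$ by at most $1$, then
$|\mu(F^2(Y-\mu Y))|\le C\sqrt N\Vert F\Vert_1^2$.
\end{lem}

\begin{proof}
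Let $\LL'$ generate the dynamics in which each point, at rate one, attempts a
jump to a uniform position. We couple two copies by using the same attempts, as
in \cite{KMM}. A discrepancy disappears at rate at least $1-C\rho$ and creates
new ones at rate at most $C\rho$, where $C=C(d)$. So the Hamming distance
contracts at rate $1/2$, and $U=\int_0^\infty e^{t\LL'}(Y-\mu Y)dt$ satisfies
$|\partial U|\le4$. The quantity to estimate is
$L^{-d}\int\partial(F^2)\,\partial U\,d\mu^\sharp$. We conclude by the
Cauchy--Schwarz inequality and \eqref{long}.
\end{proof}

\begin{lem}\label{lem:weak}
Let $\Psi$ be a linear combination of test functions. There is $C_\Psi$,
independent of the $\epsilon$-corrector with $\epsilon\le1$, such that for $L$
large $\Vert\Psi(\tilde X)\Vert_1\le C_\Psi$ and
$$
|L^2\eee(F,\Psi(\tilde X))+\mu(F\,\aaa\Psi(X))|\le C_\Psi\epsilon\Vert F\Vert_1
\quad\text{for all }F.
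$$
\end{lem}

\begin{proof}
Let $\Vert F\Vert_1\le1$. By \eqref{taylor} and \eqref{current},
$$
L^2\eee(F,\tilde X_k)=L^{1-d/2}\int\nabla e_k(z/L)\cdot\mu(FJ_z)dz+o(1).
$$
For each $z$, outside an event of probability $e^{-cq}$, the estimates
\eqref{lin} apply in $Q_q(z)$ and $\nabla w(z)=\nabla m_q(z)$. Using \eqref{DQ}
and integrating by parts, we get
\begin{equation}\label{weaklin}
|L^2\eee(F,\tilde X_k)-\gamma|k|^2\mu(FX_k)|\le C_k\epsilon .
\end{equation}
Put $\Gamma_{kl}(\eta)=\frac12L^2\sum_x\int k_h\,\partial\tilde X_k\,
\partial\tilde X_l\,dy$, where the sum and the integral run over the jumps from
$\eta$. By Lemma \ref{lem:equiv} and Proposition \ref{prop:fick}, its mean is
$\gamma\chi|k|^2\delta_{kl}+O(\epsilon)$. Adding a point changes it by at most
$C'/N$. So its variance tends to $0$, and Lemma \ref{lem:TI} gives
$\mu(F^2\Gamma_{kk})\le C_k$. Denote by $\Psi_k,\Psi_{kl}$ the derivatives of
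$\Psi$ at $\tilde X$. It follows that $\Vert F\Psi_k\Vert_1\le C_\Psi$ and
$\Vert\Psi(\tilde X)\Vert_1\le C_\Psi$. By Taylor's formula and \eqref{modes},
$$
L^2\eee(F,\Psi(\tilde X))=\sum_kL^2\eee(F\Psi_k,\tilde X_k)
-\sum_{k,l}\mu(F\Psi_{kl}\Gamma_{kl})+o(1).
$$
We apply \eqref{weaklin} to $F\Psi_k$, and use \eqref{modes} to replace
$\tilde X$ by $X$.
\end{proof}

Taking $F=1$, we see that $\aaa\Psi$ has mean zero under any limit law of
finitely many $X_k$. Hence $X$ converges in law to $\mathbf g$.

\subsection{Compactness and proof of Theorem \ref{th:spec}}

\begin{lem}\label{lem:compact}
If $\Vert F_L\Vert_1$ is bounded, there are a subsequence and
$F_\infty\in L^2(\mathbf g)$ with the following property. For each $\delta>0$,
some test function $\Psi$ satisfies $\Vert F_\infty-\Psi\Vert_2\le\delta$ and
$\limsup\Vert F_L-\Psi(X)\Vert_2\le\delta$.
\end{lem}

\begin{proof}
Let $F=F_L$, fix $M$ and put $G(\bn)=\mu(F|\bn)$. By Lemma \ref{lem:TI},
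$\mu(F^2|\mathbf y|)\le C'$. So the set $\{|\mathbf y|>K\}$ carries at most
$C'/K$ of the squared norms of $F$ and $G$. The linearization of \eqref{tens}
and \eqref{long} then give $\Vert F-G\Vert_2\le C/M+o(1)$.

Let $\bn$ have sum $N-1$, and let $\nu_a=\mu(\cdot|\bn+\one_a)$. Choose a jump
$(\xi,x,y)$ uniformly among those where $\xi$ has occupation numbers $\bn$,
$x\in Q^a$ and $y\in Q^{a'}$. The law of $\xi+x$ has a density with respect to
$\nu_a$ which is proportional to $v_{a'}+O(1)$. By \eqref{conc}, this density is
$1+O(N^{-1/2})$ in $L^2$. The same holds for $\xi+y$, and therefore
$$
|G(\bn+\one_a)-G(\bn+\one_{a'})|^2\le\frac{C'}N(\nu_a+\nu_{a'})(F^2)
+\frac{C'}{N^2}\nu_a\Big(\sum_x\int(\partial F)^2dy\Big).
$$
On $\{|\mathbf y|\le K\}$ the law of $\bn$ is comparable to the uniform one, by
Lemma \ref{lem:block}. By \eqref{long}, the right hand side has mean $O(1/N)$
there. So $G$, as a function of $\mathbf y$, is locally bounded in the discrete
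$H^1$ norm of mesh $N^{-1/2}$. By Rellich's theorem, along a subsequence it is
arbitrarily close in $L^2(\mu)$ to a fixed smooth compactly supported function
of $\mathbf y$. In turn $\mathbf y$ is arbitrarily close in $L^2(\mu)$ to a
linear function of finitely many $X_k$.

A diagonal extraction gives test functions $\Psi^j$ with
$\limsup\Vert F_L-\Psi^j(X)\Vert_2\le1/j$. Since $X$ converges in law, they form
a Cauchy sequence in $L^2(\mathbf g)$. We take its limit for $F_\infty$.
\end{proof}

Let $\lambda_i(L)$ and $\lambda_i$, $i\ge1$, be the min-max values of
$-L^2\LL=NL^2(1-T)$ and of $-\aaa$. Approximate the first $i$ eigenfunctions of
$\aaa$ in graph norm by functions $\Psi$ as in Lemma \ref{lem:weak}, and use the
$\Psi(\tilde X)$ as trial functions. That lemma gives
$\limsup\lambda_i(L)\le\lambda_i$.

Conversely, take $i$ orthonormal functions spanning a space on which the
Rayleigh quotient is at most $\lambda_i(L)+o(1)$. Their limits given by Lemma
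\ref{lem:compact} are orthonormal. For a linear combination $F_L$ with limit
$F_\infty$, we expand $\eee(F_L-\Psi(\tilde X))\ge0$ and use Lemma
\ref{lem:weak}. Letting $\epsilon\to0$, we find
$$
\liminf L^2\eee(F_L)\ge-2\mathbf g(F_\infty\aaa\Psi)+\mathbf g(\Psi\aaa\Psi).
$$
The supremum over $\Psi$ is the Dirichlet form of $F_\infty$. Hence
$\lambda_i(L)\to\lambda_i$. Since $\lambda_i\to\infty$, the bottom of the
essential spectrum tends to infinity, and Theorem \ref{th:spec} is proved.

\section{Total variation estimates}\label{sec5}

Let $(\eta_n)_{n\le N^3}$ be the chain started from a cellular law, $f_n$ its
density and $\Lambda_n=\log f_n(\eta_n)$. All estimates are uniform in the
initial law. We follow $\Lambda_n$ along the trajectory. Since
$\mu(f_{n'}>Ne^A)\le e^{-A}/N$, we have
\begin{equation}\label{mono}
\Pb(\Lambda_n\le A,\ \Lambda_{n'}>A+\log N)\le1/N\quad\text{for }n\le n'.
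\end{equation}

\subsection{Conditioned occupation measures}

We denote by $\sum'$ a sum over $n\le t\le n'$ in which the two extreme terms
have weight $1/2$.

\begin{lem}\label{lem:occ}
Let $n<n'$ and $A\ge\log^2N$. Let $\bbb\subset\{\Lambda_n\le A\}$ be an event
depending on $(\eta_t)_{n\le t\le n'}$, with $\Pb(\bbb)\ge N^{-10}$. Let
$\bar f$ be the density of $(n'-n)^{-1}\sum'\Pb(\eta_t\in\cdot\,|\bbb)$ and
$s=(n'-n)/N$. Then:
\begin{enumerate}
\item[i)] $\bar f$ is regular, $\bar f\le N^{10}e^A$ and $sI(\bar f)\le2A$.
\item[ii)] If $|\partial\Phi|\le\delta$ on short jumps, then
$$
|\Eb(\Phi(\eta_{n'})-\Phi(\eta_n)|\bbb)-s\,\mu(\bar f\LL\Phi)|
\le C\delta(sN\log N)^{1/2}.
$$
\item[iii)] If $\bbb\subset\{\Lambda_{n'}>A'\}$, there is a set $B$ with
$\mu(B)\le N^{14}e^{-A'}$ and $\mu(\bar f\one_B)\ge1/2$. In particular
$A'\le2H(\bar f)+15\log N$.
\end{enumerate}
\end{lem}

\begin{proof}
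Regularity comes from Lemma \ref{lem:cell}. The conditioned law of the path has
density at most $N^{10}e^A$ with respect to the stationary one, which bounds
$\bar f$. For the Dirichlet form we use the argument of Donsker and Varadhan.
Let $U=\bar f^{1/2}+\varsigma$ with $\varsigma>0$. For the stationary chain,
$\prod U(\eta_{t+1})/TU(\eta_t)$ and its time reversal have mean $1$. Their
geometric mean $\exp\sum'\log(U/TU)(\eta_t)$ thus has mean at most $1$. By
Jensen's inequality,
$$
(n'-n)\,\mu(\bar f\log(U/TU))\le A+10\log N .
$$
Now $\log(U/TU)\ge1-TU/U$ and $\bar f/U\le\bar f^{1/2}$. Letting
$\varsigma\to0$ proves i). Azuma's inequality for the martingale associated with
$\Phi$ gives ii).

For iii), let $B_0=\{f_{n'}>e^{A'}\}$, so that $\mu(B_0)\le e^{-A'}$. Let $B$ be
the union over $0\le j\le n'-n$ of the sets $\{T^j\one_{B_0}>N^{-10}/2\}$.
Markov's inequality bounds $\mu(B)$, and the Markov property gives
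$\Pb(\bbb,\ \eta_t\notin B)\le N^{-10}/2$ for each $t$. The last claim is
\eqref{entset}.
\end{proof}

\subsection{The initial phase}

\begin{prop}\label{prop:burn}
For each $\epsilon>0$ there is a step $n_0\le\epsilon n_L$ such that
$\Pb(\Lambda_{n_0}\le A_*/2)\to1$.
\end{prop}

\begin{proof}
Let $a_0>0$ be small and $n=\lfloor a_0NL^2\log N\rfloor$. Suppose that the
event $\bbb=\{\Lambda_n>a_0N\log N\}$ has probability at least $N^{-10}$ along a
subsequence. We apply Lemma \ref{lem:occ} between the steps $0$ and $n$, with
$A=C_0N\log N$. By i) and ii), $\bar f$ satisfies the hypotheses of Proposition
\ref{prop:melt}. Then \eqref{lsi} gives $H(\bar f)=o(N\log N)$, which
contradicts iii).

Next let $\frac14(\log N)^{-d-2}\le a\le a_0$, and put
$$
\tau=C_1\big(a^{1/(d+1)}+1/\log N\big),\qquad
n'=n+\lceil\tau NL^2\log N\rceil ,
$$
where $n$ is now arbitrary. Suppose that
$\{\Lambda_n\le aN\log N,\ \Lambda_{n'}>\frac a2N\log N\}$ has probability at
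least $N^{-10}$. Lemmas \ref{lem:occ} and \ref{lem:small}, with $\iota=Ca/\tau$,
give
$$
a/3\le C(\iota/\log N+\iota^{1+1/d})\le Ca/C_1 .
$$
This is false if $C_1$ is a large constant, independent of $a_0$. We can
therefore halve $a$ repeatedly. After $O(\log\log N)$ halvings the level is
below $A_*/2$. The total number of steps is at most
$(Ca_0^{1/(d+1)}+o(1))NL^2\log N$.
\end{proof}

\subsection{Relaxation of the Fourier modes}

Given $n_0\le n_L$, put $n_j=n_0+j\lceil NL^2\rceil$ for $j\le\log^2N$, and
$$
a_j=\max(\Lambda_{n_j},\log^2N)^{1/2}.
$$
For a finite set $\jjj$ let $X(j)=(X_k(\eta_{n_j}))_{k\in\jjj}$, and let
$\mathsf E$ be the diagonal matrix with entries $e^{-\gamma|k|^2}$.

\begin{prop}\label{prop:rec}
There are a finite set $\jjj$ containing $\{|k|=1\}$ and a constant $K$ with the
following property. For every $\epsilon>0$, with probability $1-o(1)$, all $j$
such that $a_j^2\le A_*$ satisfy
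\begin{align}
|X(j+1)-\mathsf EX(j)|&\le\epsilon a_j,\label{r1}\\
a_{j+1}&\le K|X(j)|+\tfrac12e^{-\gamma}a_j+\log N .\label{r2}
\end{align}
\end{prop}

\begin{proof}
Take $\jjj$ and $C'$ from \eqref{twoscale} with $\delta=e^{-2\gamma}/50$. We may
assume that $\epsilon$ is small. Fix $j$, a level $A\in[\log^2N,2A_*]$, a step
$n'\in]n_j,n_{j+1}]$ and $k\in\jjj$. Put
$$
R=X_k(\eta_{n'})-X_k(\eta_{n_j})+\frac{\gamma|k|^2}{NL^2}{\sum}'X_k(\eta_t).
$$
Let $\bbb$ be any event as in Lemma \ref{lem:occ}, and use an
$\epsilon'$-corrector. We apply ii) of that lemma to $\Phi=\tilde X_k$, and
estimate $\mu(\bar f\LL\tilde X_k)$ by Lemma \ref{lem:linear}. Here $s\le2L^2$
and $sI(\bar f)\le2A$. By \eqref{modes} and \eqref{transp}, we can replace
$\tilde X_k$ by $X_k$ at the two ends. This gives
$$
|\Eb(R|\bbb)|\le C_k\epsilon'\sqrt A+q^CL^{-1-d/2}A
+O\big(\sqrt{\log N}+L^{-1}\sqrt A\big)\le2C_k\epsilon'\sqrt A .
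$$
So each of the events $\{\Lambda_{n_j}\le A,\ \pm R>2C_k\epsilon'\sqrt A\}$ has
probability less than $N^{-10}$. We take a union bound over $j,n',k$ and dyadic
$A$. For $\epsilon'$ small, the discrete Gronwall lemma gives \eqref{r1}. It
also gives $|X(\eta_t)|\le|X(j)|+\epsilon a_j$ for $n_j\le t\le n_{j+1}$.

For dyadic $A$ as above and dyadic $x\in[1,N]$, consider the event
$$
\{\Lambda_{n_j}\le A,\ \ |X(\eta_t)|\le x+\epsilon\sqrt A\text{ for }
n_j\le t\le n_{j+1},\ \ \Lambda_{n_{j+1}}>5\delta A+4C'x^2\}.
$$
If its probability were at least $N^{-10}$, Lemma \ref{lem:occ} and
\eqref{twoscale} would give
$$
5\delta A+4C'x^2\le4\delta A+4C'(x^2+\epsilon^2A)+O(\log N),
$$
which is false. Choosing $A\le2a_j^2$ and $x\le2|X(j)|+1$, we get \eqref{r2}.
\end{proof}

\subsection{Proof of the upper bound}

Take $n_0$ from Proposition \ref{prop:burn}. By \eqref{mono}, with probability
$1-o(1)$ one has $a_j^2\le A_*$ for all $j$. Let $\varsigma>0$ be small, and
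apply Proposition \ref{prop:rec} with $\epsilon=\varsigma e^{-\gamma}/2$. Then
$Y_j=|X(j)|+\varsigma a_j$ satisfies
$$
Y_{j+1}\le(e^{-\gamma}+\varsigma K)Y_j+\varsigma\log N,\qquad Y_0\le C\sqrt N .
$$
Given $\epsilon'>0$, we choose $\varsigma$ small and
$j=\lceil(1+\epsilon')\log N/(2\gamma)\rceil$. With probability $1-o(1)$ we
obtain $\Lambda_{n_j}\le C'\log^2N$. We condition on this event, which changes
the law by $o(1)$. The densities $f$ at all later steps are then regular and at
most $2e^{C'\log^2N}$. By Lemma \ref{lem:ent}, they satisfy
$H(f)\le CL^2I(f)+C/N$.

The move of a given sphere is the sum of a nonnegative multiplication operator
and of a compression of the convolution by $k_h$. The Fourier coefficients of
$k_h$ are averages of $\sin t/t$, hence $T\ge-1/2$. As in \cite{Mic}, we apply
$\Ent f\ge\Var\sqrt f$ to the measures $t(\eta,\cdot)$ and get
$$
H(f)-H(Tf)\ge\mu\big(\sqrt f\,(1-T^2)\sqrt f\big)\ge\frac{I(f)}{2N}
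\ge\frac c{NL^2}\Big(H(f)-\frac CN\Big).
$$
After $CNL^2\log\log N$ further steps the entropy is $o(1)$. Pinsker's
inequality and Lemma \ref{lem:cell} prove the upper bound in Theorem
\ref{th:cutoff}, since the distance to equilibrium does not increase with $n$.

\subsection{Proof of the lower bound}

We first construct an initial law. Fix $k$ with $|k|=1$, and let
$S=L^{d/2}X_k$, $t=(\log N)^{-d-1}$ and $f=e^{tS}/\mu(e^{tS})$. Put
$$
Y=L^{-d}\sum_{x\in\eta}\int_{\vvv(\eta-x)}(e_k(x/L)-e_k(y/L))dy .
$$
Then $\mu(Y)=0$ and $\Vert Y\Vert_*\le C\sqrt N$. As half of the torus is vacant,
$$
\mu(fY)=L^{-d}\int\partial f\,\partial S\,d\mu^\sharp\ge ctN .
$$
By \eqref{transp}, $ct^2N\le H(f)\le t\mu(fS)\le Ct(NH(f))^{1/2}$. Hence
$H(f)\le Ct^2N$, $\mu(fS)\ge ctN$ and $\mu(fS^2)\le Ct^2N^2$. By the
Paley--Zygmund inequality, $\{S\ge ctN/2\}$ has $f\mu$-probability bounded
below. Under $f\mu$, with probability $1-o(1)$ the occupied cells are at mutual
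distances at least $1$. Let $B$ be the union of the products of such cells which
meet $\{S\ge ctN/2\}$. By \eqref{entset}, $\mu(B)\ge e^{-Ct^2N}$.

We start the chain from the cellular law $\mu(\cdot|B)$ and take $n_0=0$. Then
$a_j^2\le Ct^2N\le A_*$ for all $j$. Write $X=(X',X'')$, where $X'$ collects the
modes with $|k|=1$. One has $|X'(0)|\ge ct\sqrt N$, and by \eqref{modes}
$|X''(0)|\le Ct\sqrt N$ with probability $1-o(1)$. So the conditions
\begin{equation}\label{cone}
|X''(j)|\le K_2|X'(j)|,\qquad a_j\le K_1|X'(j)|
\end{equation}
hold for $j=0$, with constants $K_2$ and $K_1\ge4e^\gamma(K(1+K_2)+1)$. If they
hold at $j$ and $|X'(j)|\ge\log N$, Proposition \ref{prop:rec} gives
\begin{gather*}
|X'(j+1)|\ge(e^{-\gamma}-\epsilon K_1)|X'(j)|,\\
|X''(j+1)|\le(e^{-2\gamma}K_2+\epsilon K_1)|X'(j)|,\qquad
a_{j+1}\le\tfrac34e^{-\gamma}K_1|X'(j)| .
\end{gather*}
For $\epsilon$ small, \eqref{cone} thus holds at $j+1$. Given $\epsilon'>0$, we
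choose $\epsilon$ small. With probability $1-o(1)$ we obtain
$|X'(j)|\ge\log N$ for all $j\le(1-\epsilon')\log N/(2\gamma)$. Under $\mu$ the
event $\{|X'|\ge\log N\}$ has probability $o(1)$. This completes the proof of
Theorem \ref{th:cutoff}.

\section{Appendix}

We prove Propositions \ref{prop:D} and \ref{prop:fick}. Fix
$\bar\rho\in]0,4\rho_0]$, write $\pi=\pi_{\bar\rho}$ and $Q_r=Q_r(0)$, and let
$\lambda$ be the activity. By \eqref{GNZ},
$d\pi^\sharp=\frac\lambda2\pi(d\xi)dxdy$ on the set of jumps. Let $\hhh$ be the
Hilbert space of antisymmetric translation invariant functions of a short jump,
with norm
$$
\Vert\alpha\Vert^2=\int_{z_b\in[0,1]^d}k_h\,\alpha^2\,d\pi^\sharp .
$$
Let $\hhh_0$ be the closure of the set of $\partial\Sigma u$, with $u$ bounded
and local. We say that $\alpha\in\hhh$ is \emph{closed} if there are bounded
$F_n$ such that $\partial F_n\to\alpha$ in $L^2(\pi^\sharp)$ on the short jumps
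of each bounded region. The following is the analogue of Varadhan's theorem on
closed forms. The localization by averaged conditional expectations is adapted
from \cite{JLQY,GGM}.

\begin{lem}\label{lem:closed}
If $\alpha$ is closed, there is $p\in\R^d$ such that
$\alpha-p\cdot(y-x)\in\hhh_0$.
\end{lem}

\begin{proof}
\emph{Step 1: sublinear growth.} By Lemma \ref{lem:path}, $\partial F_n$
converges locally in $L^2$ on jumps of any length. The limit, still denoted by
$\alpha$, is translation invariant and satisfies
$\alpha(\xi,x,y)+\alpha(\xi,y,y')=\alpha(\xi,x,y')$. For $v\in\Z^d$ let $P_v$ be
the uniform law on the vacant part of the smallest cube $Q_n(v)$, $n\in\N^*$,
which is at least half vacant. By \eqref{poisson}, $n$ has exponential tails. So
$\iint\alpha\,dP_vdP_{v'}$ is an integrable stationary cocycle. As $\pi$ is
mixing, the mean ergodic theorem along the axes shows that it equals
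$p\cdot(v'-v)+o(|v'-v|)$ in $L^1$, for some $p$. Its difference with
$\alpha(\xi,x,y)$, for $x$ and $y$ in the unit cubes at $v$ and $v'$, is bounded
in $L^1$. We subtract $p\cdot(y-x)$ from $\alpha$, and get
$\int_{x,y\in Q_r}|\alpha|d\pi^\sharp=o(r^{2d+1})$.

On short jumps write $|\alpha|\le K+|\alpha|\one_{|\alpha|>K}$. By Lemma
\ref{lem:path}, the jumps in $Q_r$ satisfy $|\alpha|\le CKr+\alpha_K$, where
$\int\alpha_K^2\,d\pi^\sharp\le\delta_Kr^{2d+2}$ and $\delta_K\to0$ as
$K\to\infty$. It follows that
$\int_{x,y\in Q_r}\alpha^2d\pi^\sharp=o(r^{2d+2})$.

Choose a bounded $F$ such that $\partial F$ is within distance $1$ of $\alpha$
in $L^2$ of all the jumps in $Q_r$. Let $G=F-\mu_{Q_r}F$ if $Q_r$ is dilute and
$G=0$ otherwise. By \eqref{poinc},
\begin{equation}\label{sub}
\pi(G^2)=o(r^{d+2}).
\end{equation}
On the jumps in $Q_r$ one has $|\partial G|\le|\partial F|$. On the short ones
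$\partial G-\alpha$ has squared norm $o(r^d)$, since $Q_r$ is dilute with
probability tending to $1$.

\emph{Step 2: boundary terms.} For an integer $s\le r-4$ let
$G_s=\pi(G\,|\,\eta\cap Q_s)$. If both ends of $b$ lie in $Q_{s-1}$, then
$\partial G_s(b)$ is the conditional mean of $\partial G(b)$ given
$\xi\cap Q_s$. If both lie outside $Q_s$, it vanishes. We claim that the set
$\beta_s$ of the remaining short jumps satisfies
\begin{equation}\label{bdry}
\int_{\beta_s}(\partial G_s)^2d\pi^\sharp\le C'r^{d-1}+C'\pi((G_{s+4}-G_s)^2).
\end{equation}
It suffices to bound $\pi\int(G_s(\zeta+x)-G_s(\zeta))^2dx$, where
$\zeta=\xi\cap Q_s$ and $x\in\vvv(\zeta)\cap Q_s\setminus Q_{s-h-1}$. For such
an $x$, choose a unit cube $B_x\subset Q_{s+3}\setminus Q_{s+1}$ at bounded
distance from $x$. Let $n_x$ and $v_x$ be its number of points and its vacant
volume, and let $e_x=\one_{x\in\vvv(\xi)}$. Let $\pi^\zeta$ be the law $\pi$
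conditioned on $\zeta$. Outside $Q_s$ it satisfies \eqref{GNZ} with
$S=\vvv(\zeta)\setminus Q_s$, and $\pi^{\zeta+x}$ is there $\pi^\zeta$
conditioned on $e_x=1$. Put
$c_x=\pi^\zeta(e_xn_x)=\lambda\pi^\zeta(e_xv_x)\ge c\lambda$. By \eqref{GNZ},
\begin{multline*}
\lambda\pi^\zeta\Big(e_x\int_{B_x\cap\vvv(\xi)}\partial G_{s+4}(\xi,x,y)dy\Big)
=c_x(G_s(\zeta)-G_s(\zeta+x))\\
+\Cov_{\pi^\zeta}(e_xn_x,G_{s+4})
-\lambda\pi^\zeta(e_x)\Cov_{\pi^{\zeta+x}}(v_x,G_{s+4}).
\end{multline*}
We square and integrate in $\zeta$ and $x$. The left hand side involves jumps of
bounded length in a layer of volume $O(r^{d-1})$, and contributes $O(r^{d-1})$.
By exponential decay of covariances and Schur's test,
$$
\int\Cov_{\pi^\zeta}(e_xn_x,G_{s+4})^2dx
+\sum_{x\in\zeta}\Cov_{\pi^\zeta}(v_x,G_{s+4})^2\le C\Var_{\pi^\zeta}G_{s+4},
$$
where $x$ ranges over the layer. This bounds the first covariance. It also
bounds the second one, because \eqref{GNZ} turns the integral over $x$ into a
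sum over $\zeta$. Thus \eqref{bdry} holds.

\emph{Step 3: conclusion.} Let $\delta>0$ be small and
$m=\lfloor\delta r\rfloor$. Let $U$ be the average of the $G_s$ for
$r-2m<s\le r-m$. A jump belongs to a bounded number of sets $\beta_s$, and the
increments of $G_s$ are orthogonal. By \eqref{bdry} and \eqref{sub}, the
boundary terms of $\partial U$ have squared norm at most
$C'm^{-2}(mr^{d-1}+\pi(G^2))=o(r^d)$. The other terms have squared norm at most
$C'\delta r^d$ outside $Q_{r-3m}$. Inside $Q_{r-3m}$, martingale convergence
shows that $\partial U-\alpha$ has squared norm $o(r^d)$. Hence
$\partial U-\alpha\one_{z_b\in Q_r}$ has squared norm at most
$(C'\delta+o(1))r^d$. Averaging over translations, we find that $u=U/|Q_r|$
satisfies $\Vert\partial\Sigma u-\alpha\Vert^2\le C'\delta+o(1)$.
\end{proof}

Let $\omega_*^i$ be the projection of $y_i-x_i$ on $\hhh_0^\perp$. By
\eqref{sigma} and isotropy,
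$\langle\omega_*^i,\omega_*^j\rangle=\sigma\delta_{ij}$. So
$\langle\alpha,\omega_*\rangle=\sigma p$ for $\alpha$ and $p$ as in Lemma
\ref{lem:closed}. We now express $p$ through the gradient of the density.

Let $i_0$ be a large constant and $\phi_{i_0}=\phi=\nabla m_1(0)$. For $i>i_0$,
put $\phi_i=\mu_{Q_{2^i}}(\phi_{i-1})$ if $Q_{2^i}$ is dilute and
$\phi_i=\phi_{i-1}$ otherwise. These functions are local and uniformly bounded.
By the tower property, $\phi_i=\mu_{Q_{2^i}}(\phi)$ when $Q_{2^i}$ is dilute.
Let $\nu$ be $\pi$, or a law $\mu_Q$ of density at most $5\rho_0$ with
$Q\supset CQ_{2^i}$. Lemma \ref{lem:refl} and \eqref{poisson} give
$\nu(|\phi_i|^2)\le Ce^{-c2^i}$. By \eqref{poinc} and \eqref{long},
\begin{equation}\label{tele}
|\nu(F(\phi_i-\phi_{i+1}))|\le Ce^{-c2^i}\eee_{CQ_{2^i}}(F)^{1/2}.
\end{equation}
For an arbitrary Gibbsian $\nu$, the same holds with a constant depending on
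$i$. For closed $\alpha$ we can thus define
$l_i(\alpha)=\lim_n\pi(F_n(\phi_i-\phi_{i+1}))$, and
$|l_i(\alpha)|\le Ce^{-c2^i}\Vert\alpha\Vert$ uniformly in $\bar\rho$. We claim
that
\begin{equation}\label{slope}
\sum_il_i(\alpha)=\chi p .
\end{equation}
By Lemma \ref{lem:closed} and continuity, we may assume that
$\alpha=p\cdot(y-x)+\partial\Sigma u$. Take $r=C'2^n$ and
$F=\sum_{x\in Q_r}p\cdot x+\int_{Q_r}u\circ\tau_z\,dz$. Then
$\sum_{i<n}l_i(\alpha)=\Cov(F,\phi-\phi_n)$, and $\Cov(F,\phi_n)\to0$. The
contribution of $u$ to $\Cov(F,\phi)$ tends to $0$ because $\phi$ is a spatial
derivative. The covariance measure of the points is even, decays exponentially
and has mass $\chi$. So the other contribution tends to
$-\chi\int(p\cdot y)\nabla\psi(y)dy=\chi p$, which proves \eqref{slope}.

\begin{proof}[Proof of Proposition \ref{prop:D}]
Taking $\alpha=\omega_*^1$ in \eqref{slope} gives $\chi\le C\sqrt\sigma$, that is
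$D\ge c\chi$. Taking $u=0$ in \eqref{sigma} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fick}]
We take $z=0$ and argue on each component. Choose $u$ with
$\Vert\omega-\omega_*\Vert\le\epsilon$. By \eqref{slope}, for $n$ large and all
closed $\alpha$,
\begin{equation}\label{almost}
\Big|\langle\alpha,\omega\rangle-D\sum_{i<n}l_i(\alpha)\Big|
\le2\epsilon\Vert\alpha\Vert .
\end{equation}
Let $J$ be defined like $J_0$, with $\psi$ in place of $\psi_q*\varphi$. Put
$$
W=J-D(\phi-\phi_n),\quad W_r=\int\psi_r(v)\,W\circ\tau_v\,dv,\quad
\Gamma_r=r^d\sup_F\frac{\mu_{Q_r}(FW_r)^2}{\eee_{Q_r}(F)},
$$
where the Dirichlet form is computed with $\mu_{Q_r}$. By \eqref{current} and
\eqref{tele}, $|\nu(FW)|\le C'\eee_{Q_{C'}}(F)^{1/2}$ for every Gibbsian $\nu$.
So for $r$ large $\Gamma_r$ is a bounded local function.

We claim that $\limsup_r\pi(\Gamma_r)\le C\epsilon^2$. One can choose $F$
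separately for each value of the conditioning. Hence $\pi(\Gamma_r)^{1/2}$ is
the supremum of $\pi(F_rW_r)$ over bounded $F_r$ with $\eee_{Q_r}(F_r)\le r^d$
under $\pi$. Put $\tilde F_r=\int\psi_r(v)F_r\circ\tau_{-v}\,dv$, so that
$\pi(F_rW_r)=\pi(\tilde F_rW)$. On any fixed unit cube, $\partial\tilde F_r$ has
norm at most $C$ for $r$ large. Let $\alpha$ be a local weak limit. It is
translation invariant because $|\nabla\psi_r|\le Cr^{-d-1}$. It is closed by
Mazur's lemma, and $\Vert\alpha\Vert\le C$. Along the subsequence,
$\pi(\tilde F_rW)$ tends to
$\langle\alpha,\omega\rangle-D\sum_{i<n}l_i(\alpha)$. The claim follows from
\eqref{almost}.

Fix $r$ large. By Lemma \ref{lem:equiv}, there is $\theta>0$ such that
$\mu_Q(\Gamma_r\circ\tau_v)\le C\epsilon^2$ whenever $Q=Q_q$ with $q$ large,
$|n_Q/|Q|-\bar\rho|\le2\theta$ and $|v|\le q/4$. By the Cauchy--Schwarz
inequality,
$$
|\mu_Q(F\,W_r\circ\tau_v)|\le C\epsilon r^{-d/2}\eee_{Q_r(v)}(F)^{1/2}.
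$$
For a local function $Y$, write $\overline Y=\int(\psi_q*\psi_r)(v)\,
Y\circ\tau_v\,dv$. Integrating the last estimate against $\psi_q(v)$ gives
$$
|\mu_Q(F\overline W)|\le C\epsilon q^{-d/2}\eee_Q(F)^{1/2}.
$$
With $\varphi=\psi_r*\psi$, one has $\overline J=J_0$ and
$\overline\phi=\nabla(\varphi*m_q)(0)$. By \eqref{conc},
$\overline\phi-\nabla m_q(0)$ has variance $O(q^{-d-4})$. By \eqref{DQ}, its
covariance with $F$ is $o(q^{-d/2})\ddd_Q(F)^{1/2}$. Finally write
$\phi_n=\sum_{n\le i<n'}(\phi_i-\phi_{i+1})+\phi_{n'}$, where $2^{n'}$ is a
small multiple of $q$. We use \eqref{tele} for the sum and \eqref{DQ} for the
last term, and obtain
$$
|\Cov_{\mu_Q}(F,\overline{\phi_n})|
\le(Ce^{-c2^n}+o(1))q^{-d/2}\ddd_Q(F)^{1/2}.
$$
Since $\mu_Q(\overline W)=\mu_Q(J_0)=0$ and $n$ can be taken large, this proves
the proposition with $C\epsilon$ in place of $\epsilon$.
\end{proof}

\end{document}
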